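\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PSp}{\operatorname{PSp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
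\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{A reduction theorem for the basic set conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hiss conjectured that every $p$-block of a finite group has a basic set of
ordinary irreducible characters. We reduce this conjecture, for every prime
$p$, to a condition on quasi-simple groups. For $p\geq 17$, we verify the
condition for all quasi-simple groups except those of Lie type in
characteristic $p$ whose type is neither $A_1$ nor $A_2$. For these primes,
the conjecture follows for every finite group involving neither $\PSp_4(p)$
nor $G_2(p)$, and for every block whose defect groups have nilpotency class
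at most two. For blocks with abelian defect groups, it follows for all
$p\geq 11$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix a prime $p$. For a class function $\chi$ on a finite group $G$, we write
$\chi^\circ$ for its restriction to the $p$-regular elements. If $b$ is a
union of $p$-blocks of $G$, then, by a theorem of Brauer, the $\chi^\circ$
with $\chi\in\Irr(b)$ generate the lattice $R_p(b)=\Z\IBr(b)$. A
\emph{basic set} of $b$ is a subset of $\Irr(b)$ whose restrictions form a
$\Z$-basis of this lattice. A generating set of a lattice need not contain a
basis. Geck and Hiss asked in \cite[(1.6)]{GH} whether basic sets always
exist, and Hiss conjectured that they do (see \cite[\S1]{BG3} and
\cite[\S4]{Ma}).

The conjecture holds for $p$-soluble groups by the Fong--Swan theorem
\cite[X.2.1]{Feit}, for blocks with cyclic defect groups, and for blocks with
one irreducible Brauer character \cite{MNS}. For abelian defect groups it is
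predicted by Brou\'e's perfect isometry conjecture \cite{Broue}. Most other
results concern particular families of groups. Brunat and Gramain settled the
alternating groups \cite{BG,BG2} and, for odd $p$, their double covers
\cite{BG3}. Finite reductive groups in non-defining characteristic are
treated under various hypotheses in \cite{GH,Ge2,KT,Den,Ch}, and $\GL_n(q)$
with $n\leq4$ in defining characteristic in \cite{Br}.

To our knowledge, there has been no way to pass from such families to
arbitrary finite groups. The difficulty lies in Clifford theory. Geck
\cite{Ge2} and Denoncin \cite{Den} give criteria for a basic set to descend
to a normal subgroup. Feng and Sp\"ath \cite{FS} go up from a normal
subgroup, when the quotient is abelian and the basic set is unitriangular.
But unitriangular basic sets need not exist, even for alternating groups
\cite{BGJ}.

Our starting point is a different property of the basic set of $\A_n$
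constructed in \cite{BG}: the characters of $\sym_n$ lying over it again form
a basic set. We show that this property, required only for cyclic extensions,
is the main thing needed to control all extensions.

\begin{definition}\label{inductive}
Let $c$ be a union of blocks of a finite group $N$. A basic set $B$ of $c$ is
\emph{inductive} if the following hold.
\begin{enumerate}
\item[(I1)] $B$ is stable under the automorphisms of $N$ which stabilize $c$.
\item[(I2)] If $N\trianglelefteq P$ and $P/N$ is a $p$-group, then every
$P$-invariant $\theta\in B$ extends to $P$.
\item[(I3)] If $N\trianglelefteq G$, $c$ is $G$-stable and $G/N$ is a cyclic
$p'$-group, then the set $\Irr(G\,|\,B)$ of characters lying over $B$ is a
basic set of the union of the blocks of $G$ covering $c$.
\end{enumerate}
\end{definition}

An inductive basic set of $N$ meets each block in an inductive basic set of
that block. Our first result holds for every prime, and does not use the
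classification of finite simple groups.

\begin{theorem}\label{reduction}
Let $b$ be a $p$-block of a finite group $G$, with defect group $D$. Suppose
that $c$ has an inductive basic set whenever $K$ is a quasi-simple group with
centre of order prime to $p$, $K/Z(K)$ is involved in $G$, and $c$ is a block
of $K$ whose defect groups are isomorphic to sections of $D$. Then $b$ has a
basic set.
\end{theorem}

\begin{theorem}\label{simple}
Let $p\geq5$, and let $K$ be a quasi-simple group with centre of order prime
to $p$. Every $p$-block of $K$ has an inductive basic set in each of the
following cases.
\begin{enumerate}
\item[(a)] $K/Z(K)$ is an alternating group.
\item[(b)] $K$ is a quotient of $\bG^F$, where $\bG$ is a simple simply
connected algebraic group in characteristic different from $p$, $F$ is a
Steinberg endomorphism, and $p\neq5$ if $\bG$ has type $E_8$.
\item[(c)] $K$ is a quotient of $\SL_2(q)$, $\SL_3(q)$ or $\SU_3(q)$, where
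$q$ is a power of $p$.
\item[(d)] $p^2$ does not divide $|K|$.
\end{enumerate}
\end{theorem}

With the classification, these give unconditional results for arbitrary
finite groups.

\begin{theorem}\label{main}
Let $b$ be a $p$-block of a finite group $G$, with defect group $D$. Then $b$
has a basic set in each of the following cases.
\begin{enumerate}
\item $p\geq17$, and $G$ involves neither $\PSp_4(p)$ nor $G_2(p)$.
\item $p\geq17$, and $D$ has nilpotency class at most $2$.
\item $p\geq11$, and $D$ is abelian.
\end{enumerate}
\end{theorem}

We do not prove the whole conjecture. For $p\geq17$, what remains is the
inductive condition for the other groups of Lie type in their defining
characteristic. Smaller primes leave further cases (see Remark~\ref{small}).

The general shape of Theorem~\ref{reduction} follows the reduction theorems
for the counting conjectures, which began with \cite{IMN}. The proofs go as
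follows.
\begin{itemize}
\item For $N\trianglelefteq G$, we attach to each $p$-regular coset of $N$ a
twisted decomposition matrix, whose entries are algebraic integers. Condition
(I3) says that these matrices are invertible.
\item We deduce that a certain integer determinant is both prime to $p$ and,
up to sign, a power of $p$. This lifts basic sets through an arbitrary
quotient $G/N$. No bijection between $B$ and $\IBr(c)$ is needed.
\item For groups of Lie type, we prove invertibility by constructing enough
virtual characters which vanish on the $p$-regular elements of a coset.
\end{itemize}

Section~\ref{clifford} contains the lifting theorem, and Section~\ref{red}
the proof of Theorem~\ref{reduction}. We prove Theorem~\ref{simple} in
Sections~\ref{cross} and~\ref{defining}. Theorem~\ref{main} and some further
consequences are derived in Section~\ref{cons}. Our reference for block
theory is \cite{Nav}, and $\Zb$ denotes the ring of algebraic integers
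in $\C$.

\section{Results on basic sets and Clifford theory}\label{clifford}

In this section $N\trianglelefteq G$ and $H=G/N$. We fix a $G$-stable union
$c$ of blocks of $N$, and a $G$-stable basic set $B$ of $c$. We write
$R_p(G\,|\,c)$ for the lattice spanned by the irreducible Brauer characters
of $G$ lying over $\IBr(c)$.

\subsection{Twisted decomposition matrices}

Let $h\in H$ be $p$-regular. We view $h$ as a coset, write $h^\circ$ for the
set of its $p$-regular elements, and let $G_h$ be the preimage of
$\langle h\rangle$ in $G$. An $h$-invariant $\theta\in\Irr(N)$ extends to
$G_h$, and we let $\theta_h$ be the restriction to $h$ of an extension.
Similarly, an $h$-invariant $\varphi\in\IBr(N)$ gives a function $\varphi_h$
on $h^\circ$. These functions are unique up to roots of unity.

\begin{lemma}\label{coset}
The functions $\theta_h$ are linearly independent. If $\Theta$ is a character
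of $G_h$, then $\Theta|_h=\sum a_\theta\theta_h$, where $\theta$ runs over
the $h$-invariant elements of $\Irr(N)$, and $a_\theta$ is a sum of as many
roots of unity as the multiplicity of $\theta$ in $\Theta|_N$. The same
statements hold for Brauer characters.
\end{lemma}

\begin{proof}
An irreducible character of $G_h$ lying over a non-invariant character of $N$
is induced from a proper normal subgroup containing $N$, so it vanishes on
$h$. Those lying over an invariant $\theta$ are the distinct characters
$\lambda\hat\theta$, where $\hat\theta$ is an extension and
$\lambda\in\Irr(\langle h\rangle)$. This gives the formula. The function
$\sum_\lambda\lambda(h)^{-1}\lambda\hat\theta$ is a non-zero multiple of
$\theta_h$ extended by zero, which gives independence. As $\langle h\rangle$
is a cyclic $p'$-group, the argument applies to Brauer characters too.
\end{proof}

Let $U_h$ be the $\Zb$-span of the $\theta_h$ with $\theta\in B$ invariant
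under $h$. Let $V_h$ be the $\Zb$-span of the $\varphi_h$ with
$\varphi\in\IBr(c)$ invariant under $h$. By Lemma~\ref{coset}, restriction to
$h^\circ$ defines a map of free $\Zb$-modules
$$d_h\colon U_h\longrightarrow V_h.$$
We call $B$ \emph{unitriangular} if the decomposition matrix
$(d_{\theta\varphi})_{\theta\in B,\,\varphi\in\IBr(c)}$ is unitriangular for
some ordering of its rows and columns.

\begin{lemma}\label{criteria}
The map $d_h$ is bijective in each of the following cases.
\begin{enumerate}
\item[(i)] $\chi_h^\circ\in d_h(U_h)$ for every $h$-invariant
$\chi\in\Irr(c)$.
\item[(ii)] $\Irr(G_h\,|\,B)$ is a basic set of the blocks of $G_h$
covering $c$.
\item[(iii)] $B$ is unitriangular.
\end{enumerate}
\end{lemma}

\begin{proof}
The permutation modules $\Z B$ and $\Z\IBr(c)$ are isomorphic. Comparing the
traces of $h$, we see that $U_h$ and $V_h$ have the same rank, so
surjectivity suffices. In case (ii), surjectivity follows from
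Lemma~\ref{coset}. In case (i), it follows from that lemma and Brauer's
theorem for $G_h$.

In case (iii), the diagonal gives the only bijection $\theta\mapsto\varphi$
from $B$ to $\IBr(c)$ for which all $d_{\theta\varphi}$ are non-zero. This
bijection is therefore $G$-equivariant. The $(\theta,\varphi)$-entry of the
matrix of $d_h$ is a sum of $d_{\theta\varphi}$ roots of unity. So this
matrix is triangular, with roots of unity on its diagonal.
\end{proof}

\begin{remark}\label{sigma}
Take $g\in h^\circ$, and let $\sigma$ be the automorphism of $N$ induced by
$g$. The group $N\rtimes\langle g\rangle$ maps onto $G_h$ and onto
$N\rtimes\langle\sigma\rangle$, in both cases with a central $p'$-group as
kernel. These maps identify $h$ with $N\sigma$. They respect $p$-regularity
and, up to roots of unity, the functions $\theta_h$ and $\varphi_h$. Thus
$d_h$ depends only on $\sigma$, and we also denote it by $d_\sigma$.
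\end{remark}

\subsection{The lifting theorem}

We say that $B$ is \emph{admissible for $G$} if $d_h$ is bijective for all
$p$-regular $h\in H$, and every $\theta\in B$ extends to the preimage of a
Sylow $p$-subgroup of its stabilizer $H_\theta$. Assume this for the moment.

Let $\xi\in B$ or $\xi\in\IBr(c)$. The cohomology class of $H_\xi$ which
obstructs the extension of $\xi$ to $G_\xi$ has order prime to $p$. For
$\xi\in B$ this follows from our assumption, and for Brauer characters it is
automatic. Hence there is a central extension $\widetilde H_\xi$ of $H_\xi$
by a cyclic $p'$-group $Z_\xi$ such that $\xi$ has an extension $\tilde\xi$
to $G_\xi\times_{H_\xi}\widetilde H_\xi$. Let $\nu_\xi^{-1}$ be the linear
character of $Z_\xi$ lying under $\tilde\xi$. By Clifford theory, the map
\begin{equation}\label{corr}
\beta\longmapsto\Ind_{G_\xi}^G(\tilde\xi\beta)
\end{equation}
is a bijection $\Irr(\widetilde H_\xi\,|\,\nu_\xi)\to\Irr(G\,|\,\xi)$ if
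$\xi\in B$, and a bijection
$\IBr(\widetilde H_\xi\,|\,\nu_\xi)\to\IBr(G\,|\,\xi)$ if $\xi\in\IBr(c)$. In
both cases we put $\Lambda_\xi=\Z\IBr(\widetilde H_\xi\,|\,\nu_\xi)$.

\begin{theorem}\label{lifting}
If $B$ is admissible for $G$, then the map
$$\Delta\colon\bigoplus_{\theta\in B/G}\Lambda_\theta\longrightarrow
R_p(G\,|\,c),\qquad
\beta\longmapsto\Ind_{G_\theta}^G(\tilde\theta^\circ\beta)\quad
(\beta\in\Lambda_\theta),$$
is an isomorphism.
\end{theorem}

\begin{proof}
Put $U=\bigoplus_hU_h$, $V=\bigoplus_hV_h$ and $d=\bigoplus_hd_h$, where $h$
runs over the $p$-regular elements of $H$. For a ring $R$ with
$\Zb\subseteq R\subseteq\C$, write $RU$ and $RV$ for the extensions of
scalars. Conjugation by $G$ permutes the bases $(\theta_h)$ and $(\varphi_h)$
up to roots of unity, and $d$ is a $G$-equivariant isomorphism. Give $\C U$
and $\C V$ the Hermitian forms for which these bases are orthogonal, with
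vectors of square norm $1/|H|$. These forms are $G$-invariant.

\smallskip
\emph{Step 1: the invariants.}
Let $\CF_\xi=\C\Lambda_\xi$. This is the space of class functions $\beta$ on
the $p$-regular elements of $\widetilde H_\xi$ such that
$\beta(zx)=\nu_\xi(z)\beta(x)$ for $z\in Z_\xi$. It carries the usual form
$$\langle\beta,\beta'\rangle=\frac1{|H_\xi|}\sum_h
\beta(\tilde h)\overline{\beta'(\tilde h)},$$
where $h$ runs over the $p$-regular elements of $H_\xi$ and $\tilde h$ is a
lift of $h$.

On such a coset $h$, the function $\tilde\xi\beta$ is $\beta(\tilde h)\xi_h$
times a root of unity which does not depend on $\beta$. So
$\beta\mapsto\tilde\xi\beta$ identifies $\CF_\xi$ with the $G_\xi$-invariants
in $\bigoplus_h\C\xi_h$. Induction amounts to summing over $G/G_\xi$.
Formula \eqref{corr} therefore defines isometries
$$\bigoplus_{\theta\in B/G}\CF_\theta\simeq(\C U)^G
\qquad\text{and}\qquad
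\bigoplus_{\varphi\in\IBr(c)/G}\CF_\varphi\simeq(\C V)^G,$$
under which the $R$-valued functions correspond to $(RU)^G$ and $(RV)^G$. Let
$\Lambda$ and $\Lambda'$ be the images of $\bigoplus\Lambda_\theta$ and
$\bigoplus\Lambda_\varphi$. Then $\Lambda'=R_p(G\,|\,c)$, and $\Delta$ is the
restriction of $d$ to $\Lambda$. In particular, $\Delta$ is injective and its
image has finite index $m$ in $\Lambda'$.

\smallskip
\emph{Step 2: $m$ is prime to $p$.}
Take $R=\Zb\otimes\Z_{(p)}$. The determinant of the Brauer character table of
a finite group $X$ has square $\pm\prod_x|C_X(x)|_{p'}$, where $x$ runs over
representatives of the $p$-regular classes (see \cite[Chapter 2]{Nav}). This
is a unit of $R$, so $R\Lambda_\xi$ consists of all the $R$-valued functions
in $\CF_\xi$. Hence $R\Lambda=(RU)^G$ and $R\Lambda'=(RV)^G$. Thus $\Delta$
becomes an isomorphism over $R$, and $p\nmid m$.

\smallskip
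\emph{Step 3: $m$ is a power of $p$.}
The Gram matrix of $\IBr(\widetilde H_\xi\,|\,\nu_\xi)$ is the inverse of the
Cartan matrix of a union of blocks. So the Gram determinants $\gamma$ of
$\Lambda$ and $\gamma'$ of $\Lambda'$ are integral powers of $p$. Let $d^*$
be the adjoint of $d$. Computing the Gram determinant of $d(\Lambda)$ in two
ways gives
$$m^2\gamma'=\gamma\,\det\bigl(d^*d\mid(\C U)^G\bigr).$$
The matrix of $d^*d$ in the basis $(\theta_h)$ is invertible over $\Zb$, so
all its eigenvalues are units of $\Zb$. The determinant above is a product of
some of them. It is also a positive rational number, and hence equals $1$.
Thus $m$ is a power of $p$, and $m=1$ by Step 2.
\end{proof}

\begin{corollary}\label{I3}
A basic set of $c$ which satisfies \emph{(I1)} satisfies \emph{(I3)} if and
only if $d_\sigma$ is bijective for every automorphism $\sigma$ of $N$ which
has order prime to $p$ and stabilizes $c$.
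\end{corollary}

\begin{proof}
Necessity is Lemma~\ref{criteria}(ii). For sufficiency, apply
Theorem~\ref{lifting} with $H$ a cyclic $p'$-group. The $\widetilde H_\theta$
are then $p'$-groups, and $\Delta$ maps their irreducible characters over
$\nu_\theta$ to the restrictions of the elements of $\Irr(G\,|\,B)$.
\end{proof}

\subsection{Blocks and defect groups}

\begin{proposition}\label{blocks}
Suppose that $B$ is admissible for $G$. Let $b$ be a block of $G$ covering a
block in $c$, and let $D$ be a defect group of $b$. There is a family of
blocks $e$ of the groups $\widetilde H_\theta$ \emph{(}$\theta\in B$\emph{)},
with defect groups isomorphic to sections of $D$, such that $b$ has a basic
set if each $e$ has one.
\end{proposition}

\begin{proof}
If two elements of $\Irr(\widetilde H_\theta\,|\,\nu_\theta)$ have a common
Brauer constituent, then so do their images under \eqref{corr}. So each block
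$e$ of $\widetilde H_\theta$ over $\nu_\theta$ is sent into a single block of
$G$. We take the blocks $e$ which are sent into $b$, for $\theta\in B/G$. By
Theorem~\ref{lifting}, $\Delta$ restricts to an isomorphism
$\bigoplus_eR_p(e)\to R_p(b)$. The images under \eqref{corr} of basic sets of
these blocks therefore form a basic set of $b$.

Let $\beta\in\Irr(e)$ have height zero. Over a large enough complete discrete
valuation ring $\mathcal O$ of residue characteristic $p$, take lattices $W$
and $E$ affording $\tilde\theta$ and $\beta$. The character of the
$\mathcal OG_\theta$-lattice $W\otimes E$ induces to an irreducible character
in $b$. Its block therefore has a defect group $D_1$ contained in a conjugate
of $D$ \cite[(4.13), (6.2)]{Nav}. By Higman's criterion, the identity of
$W\otimes E$ is a relative trace from $ND_1$.

Since $\End_{\mathcal ON}(W)=\mathcal O$, we have
$\End_{\mathcal ON}(W\otimes E)\simeq\End_{\mathcal O}(E)$ as
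$H_\theta$-algebras. So $E$ is projective relative to the preimage of
$ND_1/N$ in $\widetilde H_\theta$. The Sylow $p$-subgroups of this preimage
are isomorphic to $D_1/(D_1\cap N)$. As $\beta$ has height zero, the vertices
of $E$ are the defect groups of $e$, and the result follows.
\end{proof}

\section{Reduction to quasi-simple groups}\label{red}

\subsection{Central products}

\begin{proposition}\label{products}
Let $N_1,\ldots,N_t$ be pairwise commuting subgroups of $G$ which are
permuted by conjugation. Put $N=N_1\cdots N_t$ and
$\widetilde N=N_1\times\cdots\times N_t$, and suppose that the kernel $Z_0$
of $\widetilde N\to N$ is a $p'$-group. Let $c$ be a $G$-stable union of
blocks of $N$. If every block of each $N_i$ covered by a block in $c$ has an
inductive basic set, then $c$ has a basic set which is admissible for $G$.
\end{proposition}

\begin{proof}
Choose an inductive basic set $B(c_i)$ for one pair $(N_i,c_i)$ in each
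$G$-orbit of covered blocks, and transport it to the other pairs by
conjugation. This is well defined by (I1). The blocks of $N$ are those blocks
$c_1\otimes\cdots\otimes c_t$ of $\widetilde N$ which lie over the trivial
character of $Z_0$. For the blocks in $c$, the characters
$\theta_1\otimes\cdots\otimes\theta_t$ with $\theta_i\in B(c_i)$ form a
$G$-stable basic set $B$.

Let $g\in G$ be $p$-regular. As in Remark~\ref{sigma}, we may compute
$d_{Ng}$ in $\widetilde N\rtimes\langle g\rangle$, one $g$-stable block at a
time. Its matrix is the Kronecker product of the matrices attached to the
$\langle g\rangle$-orbits of factors. We may thus assume that $g$ permutes
the factors transitively. The $g$-invariant ordinary or Brauer irreducible
characters $\xi$ of $\widetilde N$ then correspond to their first factors
$\xi_1$, which are the $g^t$-invariant ones of $N_1$.

Let $\pi\colon\widetilde N\rtimes\langle g^t\rangle\to
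N_1\rtimes\langle g^t\rangle$ be the projection, and let $\hat\xi_1$ extend
$\xi_1$. Tensor induction of $\hat\xi_1\circ\pi$ gives an extension $\hat\xi$
of $\xi$ such that
$$\hat\xi(x)=\hat\xi_1(\pi(x^t))\qquad\text{for }x\in\widetilde Ng,$$
with $x$ taken $p$-regular in the Brauer case. Hence $d_{Ng}$ and
$d_{N_1g^t}$ have the same matrix, which is invertible by Corollary~\ref{I3}.

Now let $P/N$ be a $p$-subgroup of $G/N$ fixing
$\theta=\theta_1\otimes\cdots\otimes\theta_t\in B$. Let $Q$ be a Sylow
$p$-subgroup of $P$. Each $x\in Q\cap N$ lifts to a unique $p$-element
$\tilde x$ of $\widetilde N$, and $x\mapsto\tilde x$ is a $Q$-equivariant
homomorphism. The elements $(\tilde x^{-1},x)$ form a normal subgroup of
$\widetilde N\rtimes Q$. The quotient $\widetilde P$ contains $\widetilde N$,
and $\widetilde P/Z_0\simeq P$.

Let $\widetilde P_i$ be the stabilizer in $\widetilde P$ of the factor $N_i$.
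By (I2), $\theta_i$ extends to $\widetilde P_i/\prod_{j\neq i}N_j$. Inflate
this extension to $\widetilde P_i$ and tensor induce it to $\widetilde P$.
The product of the resulting characters, with one $i$ taken from each
$\widetilde P$-orbit, extends $\theta$. It has $Z_0$ in its kernel, so it is
a character of $P$.
\end{proof}

\subsection{Proof of Theorem~\ref{reduction}}

The trivial character of a $p$-group forms an inductive basic set. So does
the set of all irreducible characters of a $p'$-group, where (I2) is the
extension theorem for coprime quotients.

Let $Z$ be the Hall $p'$-subgroup of $Z(G)$. We use induction on $|G:Z|$, the
case $G=Z$ being trivial. Suppose that $G\neq Z$. If $O_p(G)\neq1$, put
$N=O_p(G)\times Z$. Otherwise put $N=F^*(G)$. This is the central product of
the $p'$-group $F(G)$ and the components of $G$, whose centres lie in $F(G)$.
Since $F^*(G)$ contains its centralizer, $N$ properly contains $Z$ in both
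cases.

Let $c$ be the union of the blocks of $N$ covered by $b$. A block of a
component lying under $c$ has a defect group conjugate to a subgroup of $D$.
So Proposition~\ref{products} applies, and $c$ has a basic set $B$ which is
admissible for $G$.

Let $e$ be one of the blocks given by Proposition~\ref{blocks}, say a block
of $\widetilde H_\theta$. Every non-abelian simple group involved in
$\widetilde H_\theta$ is involved in $G$, and the defect groups of $e$ are
sections of $D$. So $e$ satisfies the hypothesis of the theorem. Moreover,
$Z_\theta$ is a central $p'$-subgroup of $\widetilde H_\theta$ of index at
most $|G:N|<|G:Z|$. By induction, each $e$ has a basic set, and hence so does
$b$. \qed

\section{Inductive basic sets outside the defining characteristic}
\label{cross}

From now on $p\geq5$. We use \cite[\S\S2.5, 6.1]{GLS} and \cite{Atlas} for
automorphism groups and Schur multipliers.

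\begin{lemma}\label{cyclicout}
If $Z(N)$ is a $p'$-group and $\Out(N)$ has cyclic Sylow $p$-subgroups, then
\emph{(I2)} holds for every subset of $\Irr(N)$.
\end{lemma}

\begin{proof}
If $P/N$ is a $p$-group, then $C_P(N)=Z(N)\times Q$ for a normal $p$-subgroup
$Q$ of $P$. The group $N$ embeds in $P/Q$ with cyclic quotient, so its
invariant irreducible characters extend to $P/Q$.
\end{proof}

For quasi-simple groups and $p\geq5$, the Sylow $p$-subgroups of the outer
automorphism group are cyclic, except possibly for linear and unitary groups
in characteristic different from $p$. These are treated in \S\ref{typeA}.
Everywhere else we need only check (I1) and the bijectivity of the maps
$d_\sigma$.

\subsection{Cyclic blocks and alternating groups}

Let $c$ be a block with non-trivial cyclic defect groups. The automorphisms
stabilizing $c$ act on its Brauer tree (see \cite[Chapter VII]{Feit}), and
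they fix a common vertex. Indeed, if the exceptional multiplicity is greater
than $1$, the exceptional characters are those which are not $p$-rational, so
the exceptional vertex is fixed. Otherwise the tree has $p$ vertices, and a
tree with an odd number of vertices has a unique centroid.

Match each of the other vertices with the first edge on its path to the fixed
vertex. This shows that the characters at these vertices form a unitriangular
basic set satisfying (I1). A block of defect zero obviously has such a set
too. Lemma~\ref{criteria}(iii) now gives Theorem~\ref{simple}(d).

For Theorem~\ref{simple}(a), we may assume by (d) that $K/Z(K)=\A_n$ with
$n\geq8$. Then $K$ is $\A_n$ or its double cover, and its automorphisms are
induced by $\sym_n$. Brunat and Gramain construct basic sets of $\sym_n$ and
of its double cover which are stable under multiplication by the sign
character. They also show that the constituents of the restrictions of these
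characters form a basic set of $K$; see \cite[Theorem 1.1 and the proof of
Theorem 5.2]{BG} and \cite[Corollary 4.8 and \S5]{BG3}. This basic set
satisfies (I1), and all the $d_\sigma$ are bijective by
Lemma~\ref{criteria}(ii).

\subsection{Linear and unitary groups}\label{typeA}

Let $\widetilde K=\GL_n(\eps q)$ and $K=\SL_n(\eps q)$, where $p\nmid q$ and
$\eps=-1$ indicates the unitary case. Let $N=K/Z_0$ be a quasi-simple
quotient with centre of order prime to $p$. Denoncin \cite{Den}, building on
Kleshchev and Tiep \cite{KT}, proved that $K$ has an $\Aut(K)$-stable
unitriangular basic set. We go through their method, because we need to know
the characters explicitly.

Let $\Gamma=\overline{\mathbb F}_q^\times$ and $F(x)=x^{\eps q}$. We identify
$A=\Gamma^F$ with $\Irr(\widetilde K/K)$. The irreducible characters
$\chi_\mu$ of $\widetilde K$ are labelled by the $F$-invariant functions
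$\mu$ from $\Gamma$ to partitions with $\sum_x|\mu(x)|=n$. We let one-part
partitions correspond to Steinberg characters. The group $A$ acts on labels
by translation, and field and graph automorphisms act through automorphisms
of $\Gamma$ \cite[\S3]{Den}. The central character of $\chi_\mu$ has the same
order as $\prod_xx^{|\mu(x)|}$.

Let $\mathcal M$ be the set of labels supported on $p'$-elements. Write
$\mu'\leq\mu$ if, for every $x$, the partition $\mu'(x)$ has the same size as
$\mu(x)$ and is dominated by it. By results of Dipper and Geck
\cite{Dip,Ge1}, we have $\IBr(\widetilde K)=\{\varphi_\mu\mid\mu\in\mathcal
M\}$, where
\begin{equation}\label{triangular}
\chi_\mu^\circ\in\varphi_\mu+\sum_{\mu'<\mu}\Z\varphi_{\mu'}.
\end{equation}

For $\mu\in\mathcal M$, let $\kappa=\kappa(\mu)$ be the largest power of $p$
which divides $q-\eps$ and all parts of all the $\mu(x)$. Let $A_\kappa$ be
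the subgroup of $A$ of order $\kappa$. Define a label $\mu^\natural$ by
$$\mu^\natural(xu)=\mu(x)/\kappa\qquad(x\text{ a $p'$-element},\ u\in
A_\kappa),$$
where each part is divided by $\kappa$ and all other values are empty. Put
$\widetilde B=\{\chi_{\mu^\natural}\mid\mu\in\mathcal M\}$, and let $B$ be
the set of irreducible characters of $K$ lying under $\widetilde B$.

\begin{lemma}\label{SL}
The set $B$ is an $\Aut(K)$-stable unitriangular basic set of $K$. The
characters in $\widetilde B$ are trivial on $Z(\widetilde K)_p$.
\end{lemma}

\begin{proof}
The product of the elements of $A_\kappa$ is $1$, which gives the second
assertion. The map $\mu\mapsto\mu^\natural$ commutes with $A_{p'}$ and with
field and graph automorphisms, so $B$ is $\Aut(K)$-stable.

Up to sign, $\chi_{\mu^\natural}$ is obtained by Lusztig induction from
$\GL_{n/\kappa}(\eps q)^\kappa$ of $\chi_{\mu/\kappa}^{\otimes\kappa}$ times
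a linear character of $p$-power order. Omitting that linear character does
not change the values on $p$-regular elements. By the Littlewood--Richardson
rule, $\chi_{\mu^\natural}^\circ$ is therefore $\pm\chi_\mu^\circ$ plus an
integral combination of the $\chi_{\mu'}^\circ$ with $\mu'<\mu$. The sign is
$+$, since decomposition numbers are non-negative. So \eqref{triangular} also
holds with $\chi_{\mu^\natural}$ in place of $\chi_\mu$.

An $A_{p'}$-stable unitriangular basic set of $\widetilde K$ restricts to a
unitriangular basic set of $K$, provided that each of its characters has as
many constituents on $K$ as the corresponding Brauer character
\cite[\S2.2]{Den}. For $\chi_{\mu^\natural}$ and $\varphi_\mu$, the
$p'$-parts of these two numbers both equal the order of the stabilizer of
$\mu$ in $A_{p'}$. Their $p$-parts $k(\chi_{\mu^\natural})$ and
$k(\varphi_\mu)$ count the constituents on the subgroup $J\geq K$ of index
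$|A|_p$ in $\widetilde K$.

Each constituent of $\varphi_\mu|_J$ occurs exactly once in
$\chi_{\mu^\natural}^\circ|_J$, so its stabilizer fixes a constituent of
$\chi_{\mu^\natural}|_J$. Also $A_\kappa$ fixes $\chi_{\mu^\natural}$. Hence
$$k(\varphi_\mu)\geq k(\chi_{\mu^\natural})\geq\kappa(\mu).$$
On the other hand, $\mathcal M$ labels the $p$-regular classes of
$\widetilde K$ by eigenvalues and Jordan blocks. The determinants of the
elements of the corresponding centralizer form a subgroup of $A$ whose index
has $p$-part $\kappa(\mu)$. So the class $\mu$ splits into $\kappa(\mu)$
classes of $J$. It follows that
$\sum_\mu\kappa(\mu)=|\IBr(J)|=\sum_\mu k(\varphi_\mu)$, and the above
inequalities are equalities.
\end{proof}

\begin{proposition}\label{linear}
The characters in $B$ which are trivial on $Z_0$ form an inductive basic set
of $N$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{SL} and~\ref{criteria}(iii), only (I2) is left. Let $K_1$
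consist of the elements of $\widetilde K$ whose determinant is a $p$-element,
and put $N_1=K_1/Z(\widetilde K)_pZ_0$. Let $E$ be the cyclic group of field
automorphisms of $p$-power order, and put $N_2=N_1\rtimes E$. Then $N_2/N$
maps isomorphically onto a Sylow $p$-subgroup of $\Out(N)$.

Let $P$ and $\theta$ be as in (I2). As in Lemma~\ref{cyclicout}, we may
assume that $P/N$ embeds in $\Out(N)$. After applying an automorphism of $N$,
we may assume that its image lies in that of $N_2/N$. Since
$H^2(P/N,Z(N))=0$, the extension $P$ is determined by its outer action. So we
may take $P\leq N_2$.

Suppose that $\theta$ lies under two elements $\chi=\chi_{\mu^\natural}$ and
$\chi'$ of $\widetilde B$. Then $\chi'=a\chi$ for some $a\in A$. The
$p$-parts of the elements in the support of the label of $\chi'$ form a
subgroup, and they also form the coset $a_pA_{\kappa(\mu)}$. So
$a_p\in A_{\kappa(\mu)}$, whence $\chi'=a_{p'}\chi$ and
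$\chi'|_{K_1}=\chi|_{K_1}$.

Now $\chi|_K$ is multiplicity free. Thus exactly one irreducible character
$\hat\theta$ of $(K_1)_\theta$ lies over $\theta$ and under $\widetilde B$,
and it extends $\theta$. By Lemma~\ref{SL}, it is a character of
$(N_1)_\theta$, and by uniqueness it is $P$-invariant. Its restriction to
$P\cap N_1$ extends to $P$, because $P/(P\cap N_1)$ is cyclic.
\end{proof}

\subsection{The other groups of Lie type}

Let $K=\bG^F$ be as in Theorem~\ref{simple}(b), with $\bG$ not of type $A$.
Then $p$ is good for $\bG$ and does not divide $|Z(\bG)|$. The blocks of a
central quotient of $K$ are blocks of $K$, and its automorphisms lift
uniquely to $K$. So it is enough to treat $K$ itself.

Let $\cE(K,p')$ be the union of the rational Lusztig series $\cE(K,s)$ with
$s$ a $p'$-element. This set is $\Aut(K)$-stable. Under our assumptions on
$p$, it is a basic set of $K$ by the theorem of Geck and Hiss (see
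\cite[Theorem 5.1]{GH}, \cite{Ge2} and \cite[Theorem 14.4]{CE}).

We shall carry out their argument in the presence of an automorphism. First
we make the automorphism algebraic by restriction of scalars, a device due to
Digne \cite{Digne} and used by Ruhstorfer \cite{Ru} for equivariant Jordan
decompositions.

\begin{lemma}\label{scalars}
Let $\sigma\in\Aut(K)$ have order prime to $p$. There exist a Steinberg
endomorphism $F'$ of some $\bH=\bG^f$, an algebraic automorphism $\tau$ of
$\bH$ of order prime to $p$ commuting with $F'$, and an isomorphism
$\bH^{F'}\simeq K$ which carries $\tau$ to $\sigma$ and $\cE(\bH^{F'},p')$ to
$\cE(K,p')$.
\end{lemma}

\begin{proof}
The automorphism $\sigma$ extends to a bijective endomorphism $\tilde\sigma$
of $\bG$ commuting with $F$. The group generated by the bijective
endomorphisms of $\bG$ is infinite cyclic modulo the algebraic automorphisms,
and the latter have finite order \cite[\S\S1.15, 2.5]{GLS}. Hence
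$\langle\tilde\sigma,F\rangle=A_0\times\langle F_0\rangle$, where $A_0$ is a
finite group of algebraic automorphisms and $F_0$ is a Steinberg
endomorphism. Write $F=aF_0^f$ and $\tilde\sigma=a'F_0^k$, with $a,a'\in A_0$
and $f\geq1$.

Let $A_0$ and $F_0$ act diagonally on $\bH=\bG^f$, and put
$$\rho(x_1,\ldots,x_f)=(a(x_f),x_1,\ldots,x_{f-1}),\qquad F'=F_0\rho.$$
The first projection identifies $\bH^{F'}$ with $K$. On this group
$\rho^{-1}$ acts as $F_0$, so $a'\rho^{-k}$ acts as $\sigma$. We let $\tau$
be the $p'$-part of $a'\rho^{-k}$.

The $F'$-stable maximal tori of $\bH$ are the
$\bT\times F_0(\bT)\times\cdots\times F_0^{f-1}(\bT)$ with $\bT$ an
$F$-stable maximal torus of $\bG$. If we choose Borel subgroups of the same
form, the first projection identifies the Deligne--Lusztig varieties of $\bH$
with those of $\bG$. This gives the last assertion.
\end{proof}

\begin{proposition}\label{GeckHiss}
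The basic set $\cE(K,p')$ is inductive.
\end{proposition}

\begin{proof}
Let $\sigma\in\Aut(K)$ have order prime to $p$. Apply Lemma~\ref{scalars},
and write $F$ for $F'$. Put $\widehat\bH=\bH\rtimes\langle\tau\rangle$ and
$\widehat K=\widehat\bH^F=K\rtimes\langle\tau\rangle$. Let $\chi\in\Irr(K)$
be $\tau$-invariant. By Lemmas~\ref{coset} and~\ref{criteria}(i), it suffices
to find an extension of $\chi$ to $\widehat K$ which agrees on $p$-regular
elements with an integral combination of characters lying over $\cE(K,p')$.

\smallskip
\emph{Step 1: a stable Levi subgroup.}
Let $\chi\in\cE(K,st)$, where $s$ and $t$ are the $p'$-part and the $p$-part
of a semisimple element of the dual group $\bH^{*F}$. Our assumptions on $p$
imply that $\bL^*=C_{\bH^*}(t)$ is connected and is a Levi subgroup
\cite[Proposition 13.16]{CE}. Let $\bL$ be an $F$-stable Levi subgroup of
$\bH$ dual to it, and let $\lambda$ be the linear character of $L=\bL^F$
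defined by $t$. The $K$-class of $(\bL,\lambda)$ depends only on $\chi$.

This pair can be described without duality. Let $\chi$ occur in
$R_\bT^\bH(\vartheta)$. View the $p$-part $\vartheta_p$ of $\vartheta$ as a
character of the cocharacter lattice of $\bT$, through the usual surjection
of this lattice onto $\bT^F$. Then $\bL$ is generated by $\bT$ and the root
subgroups for which $\vartheta_p(\alpha^\vee)=1$, and $\lambda$ is the unique
linear character of $L$ of $p$-power order extending $\vartheta_p$. So $\tau$
stabilizes the $K$-class of $(\bL,\lambda)$. Choose $g\in K\tau$ fixing
$(\bL,\lambda)$. Replacing $g$ by its $p'$-part, we may assume that its order
$m$ is prime to $p$.

\smallskip
\emph{Step 2: a stable parabolic subgroup.}
Since $[\bL,\bL]$ is simply connected, $[\bL,\bL]^F$ is generated by
unipotent elements, and $\lambda$ is trivial on it. Thus $\lambda$ defines a
$g$-invariant character of the cocharacter lattice of $\bL/[\bL,\bL]$. Let
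$\alpha$ be a root of $\bH$ which is not a root of $\bL$, and let $y_\alpha$
be the image of $\alpha^\vee$ in that lattice. Then
$$\lambda\Bigl(\sum_{i=0}^{m-1}g^iy_\alpha\Bigr)
=\vartheta_p(\alpha^\vee)^m\neq1,$$
so $\sum_ig^iy_\alpha\neq0$. Choose an algebraic character $\omega_0$ of
$\bL$ which is non-zero on each of these finitely many sums, and put
$\omega=\sum_ig^i\omega_0$. Then $\omega$ is $g$-invariant, and
$\langle\omega,\alpha^\vee\rangle=0$ exactly for the roots of $\bL$.

The roots with $\langle\omega,\alpha^\vee\rangle\geq0$ define a parabolic
subgroup $\bL\bV$, with unipotent radical $\bV$. It does not depend on the
choice of a maximal torus in $\bL$, so it is normalized by $g$. The group
$\widehat L=L\langle g\rangle$ therefore satisfies $\widehat L\cap K=L$ and
$\widehat LK=\widehat K$.

\smallskip
\emph{Step 3: cohomology.}
Consider the Deligne--Lusztig variety
$$\mathbf Y=\{x\bV\in\widehat\bH/\bV\mid x^{-1}F(x)\in\bV\cdot F(\bV)\}.$$
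It has a left action of $\widehat K$ and a free right action of $\widehat L$.
Take a prime $\ell\nmid|\widehat K|$, and put
$$\widehat R^i=H^i_c(\mathbf Y,\overline{\mathbb Q}_\ell)\otimes_{\widehat L}-,
\qquad \widehat R=\sum_i(-1)^i\widehat R^i.$$
Let $R^i$ be the corresponding functors from $L$ to $K$. We have
$\widehat R^i(E)|_K=R^i(E|_L)$ by \cite[\S3.A]{BDR}.

We use two results of Bonnaf\'e and Rouquier \cite[\S11]{BR}. First, $R^i$
sends characters in $\cE(L,x)$ to sums of characters in $\cE(K,x)$. Secondly,
if $C_{\bH^*}(x)\subseteq\bL^*$, then $R^i$ vanishes on $\cE(L,x)$ for
$i\neq j=\dim\mathbf Y$, and $R^j$ is a bijection $\cE(L,x)\to\cE(K,x)$.

Taking $x=st$, we get $\chi=R^j(\lambda\psi)$ for a unique $\psi\in\cE(L,s)$.
Conjugating by $g$ gives $\chi=R^j(\lambda\psi^g)$, where $\psi^g\in\cE(L,s')$
for some $p'$-element $s'$. Hence $s't$ and $st$ are conjugate in $\bH^{*F}$,
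necessarily by an element centralizing $t$. So $\psi^g\in\cE(L,s)$, and
$\psi^g=\psi$.

Choose an extension $\hat\psi$ of $\psi$ to $\widehat L$, and an extension
$\hat\lambda$ of $\lambda$ of $p$-power order. As only one degree
contributes, $(-1)^j\widehat R(\hat\lambda\hat\psi)$ is an extension of
$\chi$. All constituents of $\widehat R(\hat\psi)$ lie over $\cE(K,s)$.

It remains to compare these two virtual characters at a $p$-regular element
$x\in\widehat K$. If $l\in\widehat L$ is not $p$-regular, then the $p$-part
$(1,l_p)$ of $(x,l)$ has no fixed point on $\mathbf Y$. So the Lefschetz
number of $(x,l)$ is zero \cite[Theorem 3.2]{DL}. Thus, for a class function
$\eta$ on $\widehat L$, the value $\widehat R(\eta)(x)$ depends only on
$\eta^\circ$. As $\hat\lambda^\circ=1$, we obtain
$\widehat R(\hat\lambda\hat\psi)^\circ=\widehat R(\hat\psi)^\circ$, as
required.
\end{proof}

Propositions~\ref{linear} and~\ref{GeckHiss} prove Theorem~\ref{simple}(b).

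\section{Inductive basic sets in the defining characteristic}\label{defining}

Let $K=\bG^F$, where $\bG$ is now simple and simply connected in
characteristic $p$. Let $U$ be a Sylow $p$-subgroup of $K$, and let
$M=N_K(U)$ be the corresponding Borel subgroup. For $\chi\in\Irr(K)$, we
write $\chi^*$ for the irreducible character which is, up to sign, its
Alvis--Curtis dual.

\subsection{A criterion}

Geck \cite{Ge1} obtained triangular decomposition matrices in non-defining
characteristic by inducing characters from unipotent subgroups. Here we use
the duals of similar induced characters to obtain a triangular system of
\emph{relations} between the $\chi^\circ$.

\begin{proposition}\label{dual}
Let $X\subseteq\Irr(K)$ be an $\Aut(K)$-stable set whose cardinality is the
number of $p$-singular classes of $K$. Suppose that to each $\eta\in X$ is
attached a character $\xi_\eta\in\Irr(M)$, non-trivial on $U$, such that
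\begin{enumerate}
\item[(i)] the map $\eta\mapsto\xi_\eta$ commutes with the automorphisms of
$K$ stabilizing $M$;
\item[(ii)] the matrix $(\langle\eta'|_M,\xi_\eta\rangle)_{\eta,\eta'\in X}$
is unitriangular for some ordering of $X$.
\end{enumerate}
Then $B=\Irr(K)\setminus\{\eta^*\mid\eta\in X\}$ is an inductive basic set
of $K$.
\end{proposition}

\begin{proof}
Let $\sigma\in\Aut(K)$ have order prime to $p$. Put
$\widehat K=K\rtimes\langle\sigma\rangle$ and $h=K\sigma$. For a parabolic
subgroup $P$ of $K$, put $\widehat P=N_{\widehat K}(P)$ and $U_P=O_p(P)$. Let
$v(P)$ be the number of vertices of the corresponding simplex of the
building, and let $\operatorname{sgn}_P$ be the sign of the action of
$\widehat P$ on them. For a class function $f$ on $\widehat K$ and
$x\in\widehat P$, let $f_P(x)$ be the mean of $f$ on $xU_P$. Define
$$\cD f=\sum_P(-1)^{v(P)}\Ind_{\widehat P}^{\widehat K}
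(\operatorname{sgn}_P\cdot f_P),$$
where $P$ runs over the $\widehat K$-classes of parabolic subgroups,
including $K$. The operator $\cD$ is self-adjoint, and it commutes with
multiplication by functions on $\widehat K/K$.

If $f$ is the character of a module $E$, then $\cD f$ is the Euler
characteristic of the augmented cochain complex of the building with
coefficients $E^{U_P}$. If $E|_K$ is irreducible with character $\chi$, this
complex has cohomology in a single degree, and that cohomology affords
$\chi^*$ on $K$ \cite{DL2}. So $\cD$ sends an extension of $\chi$ to an
extension of $\chi^*$, up to sign.

In particular, let $S$ be an extension of the Steinberg character to
$\widehat K$. Then $\pm\cD S$ is a linear character of $\widehat K/K$. The
character $S$ has defect zero, so it vanishes on $p$-singular elements. By a
theorem of Feit \cite{Feit2}, $|S(x)|=|C_K(x)|_p\neq0$ for all $p$-regular
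$x\in\widehat K$.

For a class function $\phi$ on the $p$-regular elements of $\widehat K$, put
$\tilde\phi(x)=\phi(x_{p'})$. By the above, the products $S\tilde\phi$ are
exactly the class functions supported on $p$-regular elements. Two
$p'$-elements in the same coset of a normal $p$-subgroup are conjugate. So
$\tilde\phi$ is constant on the cosets of $U_P$ in $\widehat P$, and
$\cD(S\tilde\phi)=(\cD S)\tilde\phi$.

Let $\eta\in X$ be $\sigma$-invariant. By (i), $\xi_\eta$ has an extension
$\hat\xi$ to $\widehat M$. For every $\phi$, we have
$$\bigl\langle\cD\Ind_{\widehat M}^{\widehat K}\hat\xi,\,S\tilde\phi\bigr\rangle
=\bigl\langle\hat\xi,\,((\cD S)\tilde\phi)|_{\widehat M}\bigr\rangle=0,$$
because the last function is inflated from $\widehat M/U$. Hence
$\cD\Ind_{\widehat M}^{\widehat K}\hat\xi$ vanishes on $p$-regular elements.
Since $\widehat K=K\widehat M$, the character
$\Ind_{\widehat M}^{\widehat K}\hat\xi$ extends $\Ind_M^K\xi_\eta$. So
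Lemma~\ref{coset} gives a relation
$$\sum_\chi a_{\eta\chi}\,(\chi^*)_h^\circ=0,$$
where $\chi$ runs over the $\sigma$-invariant elements of $\Irr(K)$, and
$a_{\eta\chi}$ is a sum of $\langle\chi|_M,\xi_\eta\rangle$ roots of unity.

By (ii), these relations express each $(\eta^*)_h^\circ$ as a
$\Zb$-combination of the $\theta_h^\circ$ with $\theta\in B$. For $\sigma=1$
the coefficients are integers. As $|B|=|\IBr(K)|$, the set $B$ is a basic
set, and it satisfies (I1). For general $\sigma$, we conclude by
Lemma~\ref{criteria}(i).
\end{proof}

\subsection{Proof of Theorem~\ref{simple}(c)}

As before, it suffices to treat the simply connected groups.

The group $K=\SL_2(q)$ has four $p$-singular classes. Let $X$ consist of its
four characters of degree $(q\pm1)/2$. The group $M$ has four irreducible
characters which are non-trivial on $U$. They have degree $(q-1)/2$, and none
is fixed by an outer diagonal automorphism. By degrees, each $\eta\in X$
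contains exactly one of them, with multiplicity one, and we call it
$\xi_\eta$. Two elements of $X$ either have different central characters or
are exchanged by a diagonal automorphism. So the $\xi_\eta$ are distinct, and
Proposition~\ref{dual} applies.

Now let $K=\SL_3(\eps q)$, whose character table is given in \cite{SF}. Put
$\delta=\gcd(3,q-\eps)$ and $A=\{a\mid a^{q-\eps}=1\}$. For $a\in A$, put
$t_a=\operatorname{diag}(a,a^{-2},a)\in M$. Fix $1\neq u\in Z(U)$. The
$p$-singular classes are the $q-\eps$ classes of the elements $t_au$,
together with $\delta^2$ classes whose unipotent parts are regular. We take
$X=X_1\cup X_2$, defined as follows.

Let $X_1$ be the set of non-trivial irreducible characters of degree at most
$q^2+\eps q+1$. These are the Weil characters $\eta_\zeta$, with
$\zeta\in\Irr(A)$. They satisfy
$$\eta_\zeta(t_a)-\eta_\zeta(t_au)=e(a)\zeta(a),\qquad\text{where }
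e(a)=\begin{cases}q^2&\text{if }a^3=1,\\ \eps q&\text{otherwise.}\end{cases}$$
For $\eta=\eta_\zeta$, let $\xi_\eta$ be the sum of the constituents of
$\eta|_M$ which are non-trivial on $Z(U)$, counted with multiplicities. Then
$$\xi_\eta(t_a)=(1-q^{-1})\,e(a)\zeta(a).$$
So the $\xi_\eta$ are distinct and have degree $q(q-1)$. The irreducible
characters of $U$ which are non-trivial on $Z(U)$ have degree $q$, and $M$ is
transitive on the $q-1$ non-trivial characters of $Z(U)$. Hence the
$\xi_\eta$ are irreducible.

If $\delta=1$, let $X_2$ consist of the Steinberg character. If $\delta=3$,
let $X_2$ be the set of the nine irreducible characters which are not
invariant under $\widetilde K=\GL_3(\eps q)$. They form three
$\widetilde K$-orbits, with distinct central characters. In both cases, each
orbit sum is the restriction of a regular character of $\widetilde K$, that
is, a constituent of its multiplicity-free Gelfand--Graev character
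\cite[Chapter 14]{DM}. So each orbit sum contains every non-degenerate linear
character of $U$ exactly once.

These linear characters form $\delta$ orbits under $M$, which are permuted
transitively by the diagonal automorphisms. Thus each $\eta\in X_2$ has
exactly one constituent $\xi_\eta$ on $M$ lying over them. It has
multiplicity one, and the $\xi_\eta$ are distinct.

The characters in $X_1$ extend to non-regular characters of $\widetilde K$,
so they contain no $\xi_\eta$ with $\eta\in X_2$. The matrix in
Proposition~\ref{dual}(ii) is therefore block triangular, with two identity
matrices on the diagonal. All our definitions are invariant under the
automorphisms stabilizing $M$, and $|X|=q-\eps+\delta^2$. So
Proposition~\ref{dual} applies. \qed

\section{Consequences for arbitrary finite groups}\label{cons}

\subsection{Proof of Theorem~\ref{main}}

Let $p\geq7$. By the classification, a quasi-simple group is a cover of an
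alternating group, a quotient of some $\bG^F$ with $\bG$ simply connected, or
one of finitely many other groups. The latter are the covers of the sporadic
groups, the Tits group, and the exceptional covers of groups of Lie type.
Their orders \cite{Atlas} are divisible by $p^2$ only when the simple
quotient appears in the following table.
\begin{equation}\label{table}
\begin{array}{c|l}
p&K/Z(K)\\ \hline
7&He,\ O'N,\ Co_1,\ Fi_{24}',\ Th,\ \mathbb B,\ \mathbb M,\ F_4(2),\
{}^2E_6(2)\\
11&J_4,\ \mathbb M\\
13&\mathbb M
\end{array}
\end{equation}

Let $K$ and $c$ be as in Theorem~\ref{reduction}, and suppose that $K$ is not
covered by Theorem~\ref{simple}. Then either $K/Z(K)$ appears in
\eqref{table}, or $K$ is of Lie type in characteristic $p$, of type other
than $A_1$, $A_2$ and ${}^2A_2$. In the second case, $K$ involves $G_2(p)$ if
it has type $G_2$ or ${}^3D_4$, and it involves $\PSp_4(p)$ otherwise. This
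proves (1).

The Sylow $p$-subgroups of $\PSp_4(p)$ and $G_2(p)$ have class $3$ and $5$.
In the defining characteristic, the defect groups of a block of $K$ are
trivial or are Sylow $p$-subgroups \cite{Hum}. So if $D$ has class at most
$2$ and we are in the second case, then $c$ has defect zero. Its only
character forms an inductive basic set, by Lemmas~\ref{criteria}(iii)
and~\ref{cyclicout}. This proves (2).

For (3), it remains to treat a block $c$ of $J_4$ or $\mathbb M$ with abelian
defect groups. Both groups have trivial Schur multiplier and no outer
automorphisms, so any basic set of $c$ is inductive. Sambale \cite{Sa} proved
that every block of a sporadic group with abelian defect groups is isotypic,
and so perfectly isometric, to its Brauer correspondent. The correspondent
has a normal defect group. Its irreducible Brauer characters lie in blocks of
defect zero of the quotient by that group, so they lift, and the lifts form a
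basic set. Perfect isometries preserve basic sets
\cite[Proposition 2.2]{BG}, so $c$ has one. \qed

\subsection{Further consequences}

The lifting theorem also applies to groups which do involve $\PSp_4(p)$ or
$G_2(p)$, provided that we control the quotient.

\begin{corollary}
Let $p\geq5$, and let $N\trianglelefteq G$ be a central product of
quasi-simple groups as in Theorem~\ref{simple}\emph{(b)} or \emph{(c)}. If
$G/N$ is $p$-soluble, then $G$ has a basic set. In particular, for $p\geq7$,
every almost simple group whose socle is of Lie type in characteristic
different from $p$ has a basic set.
\end{corollary}

\begin{proof}
By Proposition~\ref{products}, $N$ has a basic set which is admissible for
$G$. The groups $\widetilde H_\theta$ are $p$-soluble, so we conclude by
Proposition~\ref{blocks} and the Fong--Swan theorem. For the last assertion,
outer automorphism groups of simple groups are soluble, and the Tits group is
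handled in the same way using Theorem~\ref{simple}(d).
\end{proof}

\begin{remark}
A hypothesis on the sections of $G$, rather than on its composition factors,
is to be expected in Theorem~\ref{reduction}. Any finite group $X$ embeds in
some $\A_n$. Form the wreath product of a cyclic group of prime order
$\ell\neq p$ with $\A_n$, acting on the cosets of $X$. A linear character of
the base group which is non-trivial on exactly one factor has inertia
quotient isomorphic to $X$, and it extends to its inertia group. The blocks
lying over it have the decomposition matrix of $X$. So the conjecture for
groups with only cyclic and alternating composition factors is already
equivalent to the full conjecture.
\end{remark}

\begin{remark}\label{small}
For $p\in\{7,11,13\}$, the proof shows that parts (1) and (2) of
Theorem~\ref{main} hold as soon as $G$ involves no group in the corresponding
row of \eqref{table}. Deciding the inductive condition for those groups is a
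finite computation with ordinary character tables, which we have not carried
out. For $p\leq5$, one must also deal with bad primes for groups of Lie type.
The main open case is the defining characteristic in higher rank. If those
groups have inductive basic sets, then Theorems~\ref{reduction}
and~\ref{simple} give the conjecture for all finite groups and all $p\geq17$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BDR} C. Bonnaf\'e, J.-F. Dat and R. Rouquier, Derived categories and
Deligne--Lusztig varieties II, \emph{Ann. of Math.} 185 (2017), 609--670.

\bibitem{BR} C. Bonnaf\'e and R. Rouquier, Cat\'egories d\'eriv\'ees et
vari\'et\'es de Deligne--Lusztig, \emph{Publ. Math. IH\'ES} 97 (2003), 1--59.

\bibitem{Broue} M. Brou\'e, Isom\'etries parfaites, types de blocs,
cat\'egories d\'eriv\'ees, \emph{Ast\'erisque} 181--182 (1990), 61--92.

\bibitem{Br} O. Brunat, Basic sets in defining characteristic for general
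linear groups of small rank, \emph{J. Pure Appl. Algebra} 213 (2009),
698--710.

\bibitem{BG} O. Brunat and J.-B. Gramain, A basic set for the alternating
group, \emph{J. Reine Angew. Math.} 641 (2010), 177--202; arXiv:0810.1840.

\bibitem{BG2} O. Brunat and J.-B. Gramain, A $2$-basic set of the alternating
group, arXiv:0902.3845.

\bibitem{BG3} O. Brunat and J.-B. Gramain, Basic sets for the double covering
groups of the symmetric and alternating groups in odd characteristic,
arXiv:1606.02631.

\bibitem{BGJ} O. Brunat, J.-B. Gramain and N. Jacon, On unitriangular basic
sets for symmetric and alternating groups, arXiv:2011.00815.

\bibitem{CE} M. Cabanes and M. Enguehard, \emph{Representation theory of
finite reductive groups}, Cambridge University Press, 2004.

\bibitem{Ch} R. Chaneb, Basic sets for unipotent blocks of finite reductive
groups in bad characteristic, arXiv:1807.11325.

\bibitem{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and
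R. A. Wilson, \emph{Atlas of finite groups}, Clarendon Press, 1985.

\bibitem{DL} P. Deligne and G. Lusztig, Representations of reductive groups
over finite fields, \emph{Ann. of Math.} 103 (1976), 103--161.

\bibitem{DL2} P. Deligne and G. Lusztig, Duality for representations of a
reductive group over a finite field, \emph{J. Algebra} 74 (1982), 284--291.

\bibitem{Den} D. Denoncin, Stable basic sets for finite special linear and
unitary groups, \emph{Adv. Math.} 307 (2017), 344--368; arXiv:1706.09595.

\bibitem{Digne} F. Digne, Descente de Shintani et restriction des scalaires,
\emph{J. London Math. Soc.} 59 (1999), 867--880.

\bibitem{DM} F. Digne and J. Michel, \emph{Representations of finite groups
of Lie type}, Cambridge University Press, 1991.

\bibitem{Dip} R. Dipper, On the decomposition numbers of the finite general
linear groups II, \emph{Trans. Amer. Math. Soc.} 292 (1985), 123--133.

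\bibitem{Feit} W. Feit, \emph{The representation theory of finite groups},
North-Holland, 1982.

\bibitem{Feit2} W. Feit, Extending Steinberg characters, in \emph{Linear
algebraic groups and their representations}, Contemp. Math. 153 (1993), 1--9.

\bibitem{FS} Z. Feng and B. Sp\"ath, Unitriangular basic sets, Brauer
characters and coprime actions, arXiv:2111.13903.

\bibitem{Ge1} M. Geck, On the decomposition numbers of the finite unitary
groups in non-defining characteristic, \emph{Math. Z.} 207 (1991), 83--89.

\bibitem{Ge2} M. Geck, Basic sets of Brauer characters of finite groups of
Lie type II, \emph{J. London Math. Soc.} 47 (1993), 255--268.

\bibitem{GH} M. Geck and G. Hiss, Basic sets of Brauer characters of finite
groups of Lie type, \emph{J. Reine Angew. Math.} 418 (1991), 173--188.

\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The
classification of the finite simple groups, Number 3}, Amer. Math. Soc.,
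1998.

\bibitem{Hum} J. E. Humphreys, Defect groups for finite groups of Lie type,
\emph{Math. Z.} 119 (1971), 149--152.

\bibitem{IMN} I. M. Isaacs, G. Malle and G. Navarro, A reduction theorem for
the McKay conjecture, \emph{Invent. Math.} 170 (2007), 33--101.

\bibitem{KT} A. S. Kleshchev and P. H. Tiep, Representations of finite
special linear groups in non-defining characteristic, \emph{Adv. Math.} 220
(2009), 478--504.

\bibitem{Ma} G. Malle, Local-global conjectures in the representation theory
of finite groups, arXiv:1512.01145.

\bibitem{MNS} G. Malle, G. Navarro and B. Sp\"ath, On blocks with one modular
character, arXiv:1509.08268.

\bibitem{Nav} G. Navarro, \emph{Characters and blocks of finite groups},
Cambridge University Press, 1998.

\bibitem{Ru} L. Ruhstorfer, Derived equivalences and equivariant Jordan
decomposition, arXiv:2010.04468.

\bibitem{Sa} B. Sambale, Brou\'e's isotypy conjecture for the sporadic groups
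and their covers and automorphism groups, \emph{Internat. J. Algebra Comput.}
25 (2015), 951--976.

\bibitem{SF} W. A. Simpson and J. S. Frame, The character tables for
$\SL(3,q)$, $\SU(3,q^2)$, $\operatorname{PSL}(3,q)$,
$\operatorname{PSU}(3,q^2)$, \emph{Canad. J. Math.} 25 (1973), 486--494.

\end{thebibliography}

\end{document}
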